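\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Zb}{\overline{\mathbb{Z}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
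\DeclareMathOperator{\ad}{ad}

\title{Finiteness of central zeros in $p$-power towers of modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conjecture of Greenberg predicts that, among the newforms with trivial character and level supported on a fixed finite set of primes, only finitely many have a central zero not forced by the functional equation. Given $N$ and a prime $p$, we show that in all but finitely many even weights $k$, only finitely many non-CM newforms of level dividing $Np^\infty$ have root number $+1$ and $L(f,k/2)=0$. We use $p$-adic logarithms of Heegner points to confine these forms to finitely many $p$-adic curves, and then prove a rigidity theorem for Hecke fields along an arbitrary curve in the spectrum of the $p$-adic Hecke algebra.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Greenberg's conjecture}

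All newforms in this article are cuspidal, of even weight and with trivial character. If $f$ has weight $k$, then its root number $\varepsilon(f)$ determines the parity of the order of $L(f,s)$ at $s=k/2$. How often is this order larger than parity requires? When the ramification of $f$ is restricted, the expected answer goes back to Greenberg \cite{Gre94}. (It is most often quoted for a single Hida family.)

\begin{conjecture}[Greenberg]\label{conj}
Let $\Sigma$ be a finite set of primes. Only finitely many newforms $f$ of level supported on $\Sigma$ have $\operatorname{ord}_{s=k/2}L(f,s)\ge2$.
\end{conjecture}

We consider the case in which the level grows at one prime. Fix a prime $p$ and an integer $N\ge1$ prime to $p$, and put
$$\cN_k=\{\text{newforms of weight $k$ and level dividing $Np^n$ for some $n$}\}.$$
We call a newform $f$ of weight $k$ \emph{exceptional} if $\varepsilon(f)=+1$ and $L(f,k/2)=0$. Our main result is the following.

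\begin{theorem}\label{thm:main}
For all but finitely many even $k$, the set $\cN_k$ contains only finitely many exceptional forms without complex multiplication.
\end{theorem}

There is no hypothesis on $p$, on $N$, on the residual representations or on the local components at $p$. In particular, the theorem covers forms which are supercuspidal at $p$, and no twist of such a form has finite slope. Kato's theorem \cite[Theorem 14.2]{Kat04} gives the following consequence.

\begin{corollary}
For all but finitely many even $k$, there is an integer $n_0=n_0(N,p,k)$ with the following property. Every non-CM form $f\in\cN_k$ of root number $+1$ and level divisible by $p^{n_0}$ satisfies $L(f,k/2)\ne0$, and $H^1_f(\Q,V_{f,\lambda}(k/2))=0$ for every prime $\lambda$ of its Hecke field.
\end{corollary}

\begin{remark}
Theorem \ref{thm:main} is not the whole of Conjecture \ref{conj}. It says nothing about root number $-1$, or about levels growing at two primes. The finite set of excluded weights depends on $(N,p)$ and is not effective, and we cannot rule out that it contains $k=2$. The CM forms in $\cN_k$ fall into finitely many anticyclotomic families of the kind studied in \cite{Roh84a,Gre85}, and we leave them aside.
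\end{remark}

\subsection{Hecke fields along $p$-adic curves}

Each $f\in\cN_k$ defines a point of the $p$-adic Hecke algebra $\T$ of tame level $N$ (see \S\ref{sec:notation}). By a \emph{curve} we mean a quotient of $\T$ which is a domain of characteristic zero and Krull dimension two. Let $\Q(f)$ be the Hecke field of $f$, and put
$$\delta(f)=[\Q(f)(\mu_{p^\infty}):\Q(\mu_{p^\infty})].$$
We will show that the exceptional forms lie on finitely many curves, and that $\delta(f)$ is bounded on the exceptional forms of each weight (Theorem \ref{thm:curves}). Theorem \ref{thm:main} then follows from a statement which does not involve $L$-functions.

\begin{theorem}[Theorem \ref{thm:rigid}]\label{thm:rigidintro}
For a given curve, there are only finitely many weights $k$ such that the curve carries an infinite set of non-CM forms $f\in\cN_k$ on which $\delta(f)$ is bounded.
\end{theorem}

\subsection{Comparison with previous methods}
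\begin{enumerate}
\item Mollified moments give nonvanishing for a positive proportion of newforms. See Iwaniec--Sarnak \cite{IS00}, and Balkanova--Frolenkov \cite{BF18} for prime power level.
\item Finiteness theorems are known for families of twists, by work of Rohrlich \cite{Roh84a,Roh84b}, Greenberg \cite{Gre85}, Vatsal \cite{Vat02} and Cornut \cite{Cor02}. There the Galois group permutes the family explicitly, which is not the case for $\cN_k$. Inside one Hida family, information can be propagated from a member at which it is already known; see Vigni \cite{Vig26} for a recent example.
\item The interpolation of logarithms of Heegner points is due to Bertolini--Darmon--Prasanna \cite{BDP13} and Liu--Zhang--Zhang \cite{LZZ18}. We use it in the form given by Kriz--Li \cite{KL16,KL19}, which allows any power of $p$ in the level. The proof of Theorem \ref{thm:heegner}(3) is an instance of their method of showing that such a logarithm is a unit by an Eisenstein congruence.
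\item The principle that small Hecke fields over $\Q(\mu_{p^\infty})$ should force complex multiplication is due to Hida \cite{Hid11}, who considered ordinary families. Related rigidity arguments, with bounded sums of roots of unity and with torsion points of formal tori, appear in the work of Stubley \cite{Stu21} and Serban \cite{Ser19}. An ordinary family comes with a weight coordinate. A general curve does not, and we have to construct one.
\item Our multiplicity bounds rest on Harris's theorem \cite{Har79}, as do those of Calegari--Emerton \cite{CE09}, Marshall \cite{Mar12} and Fu \cite{Fu24}. The induction on the level, with a change of prime at each step, is in the spirit of Khare--Wintenberger \cite{KW09}.
\end{enumerate}

\subsection{Strategy of the proof}

Logarithms of Heegner points define elements of $\T$. In weight two, the Gross--Zagier formula gives a linear relation between their squares and twisted modular symbols, and a congruence carries this relation to all weights. We obtain an ideal $I\subset\T$ which vanishes at every exceptional form. For $(N,p)=(1,2)$ it is the unit ideal. Being exceptional does not depend on $p$, so we can add primes to the level one at a time and deduce that $I$ always cuts out at most a union of curves. All Galois conjugates of an exceptional form lie on these curves, and this bounds $\delta(f)$.

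If a curve carries infinitely many such forms of one weight, then the Hecke operators become algebraic functions of roots of unity along it. Ax's theorem shows that different weights lead to the same multiplicative coordinate, up to translation. The translations grow with the weight, because Hecke eigenvalues cannot be too divisible. The Ramanujan bound then forces $T_\ell$ to be constant for a positive density of primes $\ell$, which is impossible without complex multiplication.

\subsection{Structure of the paper}

The ideal $I$ is constructed in \S\ref{sec:heegner}, and its zero locus is bounded in \S\ref{sec:curves}. In \S\ref{sec:div} we prove the result on divisibility of Hecke eigenvalues. Theorems \ref{thm:rigidintro} and \ref{thm:main} are proved in \S\ref{sec:rigid}.

\section{Heegner points and central values in all weights}\label{sec:heegner}

\subsection{Notations and conventions}\label{sec:notation}

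We fix an isomorphism $\C\cong\C_p$, so that $\Qb\subset\Qb_p\subset\C$. Enlarging $N$, we always assume that $4\mid N$ if $p$ is odd. Let $\theta=q\,d/dq$.

Let $\T$ be the inverse limit over $n$ of the $\Z_p$-Hecke algebras generated by the $T_\ell$, $\ell\nmid Np$, on $M_2(\Gamma_0(Np^n))$. We use the following standard facts (see \cite{Eme11}). The ring $\T$ is reduced, and is a finite product of complete Noetherian local rings. It carries a two-dimensional Galois pseudo-representation, unramified outside $Np$, with cyclotomic determinant and Frobenius traces $T_\ell$. Every $f\in\cN_k$ defines a continuous homomorphism
$$\lambda_f:\T\to\Zb_p,\qquad T_\ell\mapsto \ell^{1-k/2}a_\ell(f);$$
this also follows from \eqref{eq:hom} below. We say that $f$ \emph{kills} an ideal if $\lambda_f$ vanishes on it.

A pair $(D,d)$ of coprime fundamental discriminants is \emph{admissible} if $D\ge1$, $d<0$, and both are squares in $\Z_\ell^\times$ for every $\ell\mid Np$. For $f\in\cN_k$ we then have
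$$\varepsilon(f\otimes\chi_D)=\varepsilon(f),\qquad \varepsilon(f\otimes\chi_d)=-\varepsilon(f).$$
By Friedberg--Hoffstein \cite[Theorem B]{FH95}, among the quadratic twists of $f$ with prescribed local behavior at a finite set of places containing $\infty$ and the primes of the level, infinitely many have central order of vanishing at most one.

\subsection{Main theorem}

\begin{theorem}\label{thm:heegner}
There are elements $t_{D,d}\in\T$, indexed by the admissible pairs, with the following properties.
\begin{enumerate}
\item For every $k$ and every $f\in\cN_k$,
$$\lambda_f(t_{1,d})^2\,\sqrt D\,L(f\otimes\chi_D,k/2)=\lambda_f(t_{D,d})^2\,L(f,k/2).$$
\item For every $f\in\cN_2$ there is a pair with $\lambda_f(t_{D,d})\ne0$.
\item If $(N,p)=(1,2)$, then $t_{1,-7}$ is a unit.
\end{enumerate}
\end{theorem}

Let $I$ be the ideal generated by the $t_{1,d}$, and let $J$ be the ideal generated by all the $t_{D,d}$.

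\begin{corollary}\label{cor:ideal}
Every exceptional $f\in\cN_k$ kills $I$. Conversely, if $f\in\cN_k$ has root number $+1$, kills $I$ and does not kill $J$, then $f$ is exceptional.
\end{corollary}

\begin{proof}
Both claims follow from Theorem \ref{thm:heegner}(1). For the first, given $d$, choose an admissible pair $(D,d)$ with $L(f\otimes\chi_D,k/2)\neq0$.
\end{proof}

\subsection{Construction of $t_{D,d}$}

Let $K=\Q(\sqrt{Dd})$, and let $\chi$ be the genus character attached to $(D,d)$. Every $\ell\mid Np$ splits in $K$. Choose a prime $\mathfrak l$ above each such $\ell$, taking above $p$ the prime given by $K\subset\Qb_p$. Then $\chi(\mathfrak l)=1$. These choices give compatible Heegner points $x_\fa\in X_0(R)$, indexed by the ideal classes of $K$, for all $R$ dividing a power of $Np$. They have ordinary reduction at $p$, and their level structure at $p$ is the canonical subgroup. Put
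$$y_{D,d}=\sum_\fa\chi(\fa)([x_\fa]-[\infty]).$$
This divisor is defined over $\Q(\sqrt D,\sqrt d)\subset\Q_p$.

For $f\in\cN_2$, let $f^\flat=\sum_{(m,Np)=1}a_m(f)q^m$, and let $g$ be a linear combination of such forms. Then $\theta^{-1}g$ is a $p$-adic modular form of weight zero. By Coleman integration (\cite[Appendix A]{LZZ18}, as used in \cite[\S2]{KL16} and \cite{KL19}), its value at $x_\fa$ is the $p$-adic logarithm of $[x_\fa]-[\infty]$ with respect to $g\,dq/q$. Hence
\begin{equation}\label{eq:coleman}
\sum_\fa\chi(\fa)(\theta^{-1}g)(x_\fa)=\log_g(y_{D,d}).
\end{equation}
If $g\in\Z_p[[q]]$, then the right side lies in $\Q_p$, and the left side is integral by the $q$-expansion principle.

A $\Z_p$-valued linear form $\phi$ on the cuspidal quotient of $\T$ of level $Np^n$ gives such a form, namely $g=\sum_{(m,Np)=1}\phi(T_m)q^m$. By duality, \eqref{eq:coleman} is therefore an element of that quotient. These elements are compatible as $n$ varies, and we let $t_{D,d}\in\T$ be any lift of their limit.

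Write $f^\flat=\sum_m c_mf(q^m)$. The degeneracy maps $z\mapsto mz$ translate the $x_\fa$ by products of the classes $\mathfrak l^{\pm1}$, on which $\chi$ is trivial. Therefore
\begin{equation}\label{eq:log}
\lambda_f(t_{D,d})=\prod_{\ell\mid Np}L_\ell(f,1)^{-1}\cdot\log_f(y_{D,d})\qquad(f\in\cN_2),
\end{equation}
where $y_{D,d}$ is now taken at the level of $f$. The product of Euler factors is nonzero.

\subsection{Weight two}

Let $f\in\cN_2$, and let $y^f_{D,d}$ be the $f$-component of $y_{D,d}$. Since $Dd\equiv1\pmod 8$, the Gross--Zagier formula \cite[Theorem I.6.3]{GZ86} gives
\begin{equation}\label{eq:GZ}
\sqrt{|Dd|}\cdot\frac{d}{ds}\Big(L(f\otimes\chi_D,s)L(f\otimes\chi_d,s)\Big)\Big|_{s=1}=C_f\,\hat h(y^f_{D,d}).
\end{equation}
Here $\hat h$ is the absolute N\'eron--Tate height, and $C_f>0$ depends only on $f$. By Kolyvagin--Logachev \cite{KoL89}, if $\psi$ is a quadratic or trivial character and $L(f\otimes\psi,s)$ has order $r\le1$ at $s=1$, then the $(f,\psi)$-eigenspace in the algebraic points of the modular Jacobian has dimension $r$.

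\begin{lemma}\label{lem:two}
Parts (1) and (2) of Theorem \ref{thm:heegner} hold for $f\in\cN_2$.
\end{lemma}

\begin{proof}
If $\varepsilon(f)=-1$, both sides of (1) vanish. Suppose $\varepsilon(f)=+1$. If $L'(f\otimes\chi_d,1)=0$, both sides vanish by \eqref{eq:log} and \eqref{eq:GZ}. Otherwise the $(f,\chi_d)$-eigenspace is a line. The point $y^f_{D,d}$ lies on this line: either it is zero, or $L(f\otimes\chi_D,1)\ne0$ and its $\chi_D$-component vanishes. On a line, $\log_f^2$ is a multiple of $\hat h$. Thus
$$\lambda_f(t_{D,d})^2=c\,\sqrt D\,L(f\otimes\chi_D,1)$$
with $c$ independent of $D$, which gives (1).

For (2), choose $(D,d)$ so that \eqref{eq:GZ} is nonzero. The image of $y_{D,d}$ in the simple abelian variety $A_f/\Q$ has infinite order, and the Galois group acts by signs on a nonzero multiple $P$ of it. The identity component of the Zariski closure of $\Z P$ is then defined over $\Q$, so it equals $A_f$. If $\log_f(P)=0$, the $p$-adic analytic subgroup theorem \cite{FP15} places $P$ in an algebraic subgroup whose Lie algebra is annihilated by $f\,dq/q$. This is a contradiction.
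\end{proof}

\subsection{The proof of Theorem \ref{thm:heegner}}

We first prove (1). Let $f$ have weight $k=2\kappa$ and level dividing $Np^n$, with $n\geq2$. In the torsion-free $\T$-module $H_n=H_1(X_0(Np^{2n}),\mathrm{cusps};\Z_p)$, put
$$z_D=\sum_{a\bmod D}\chi_D(a)\{a/D,\infty\}.$$
Fix a prime $\ell_0\nmid Np$. We claim that
\begin{equation}\label{eq:symbol}
(T_{\ell_0}-\ell_0-1)\big(t_{1,d}^2\,z_D-t_{D,d}^2\,z_1\big)=0.
\end{equation}
The boundary of $z_D$ is a multiple of $[\infty]-[0]$, which is killed by $T_{\ell_0}-\ell_0-1$. So the left side is an absolute homology class, and it is fixed by complex conjugation. It suffices to pair it with the forms $g(mz)$, where $g\in\cN_2$ and $m\mid Np^{2n}$. As $\chi_D(m)=1$, the integral of $g(mz)$ over $z_D$ is a fixed constant times $m^{-1}\sqrt D\,L(g\otimes\chi_D,1)$. The claim now follows from Lemma \ref{lem:two}.

The integrals $\int_r^sf(z)P(z)\,dz$, for cusps $r,s$ and $P\in\Z[z]$ of degree at most $k-2$, generate a finitely generated group. Choose $c\ne0$ which multiplies them all into $\cO_{\C_p}$, and define
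$$\varphi\{r,s\}=c\int_{p^nr}^{p^ns}f(z)z^{\kappa-1}\,dz\pmod{p^n}.$$
After conjugation by $z\mapsto p^nz$, the elements of $\Gamma_0(Np^{2n})$ lie in $\Gamma_0(Np^n)$ and are diagonal modulo $p^n$. The usual matrices defining $T_\ell$ also become diagonal modulo $p^n$. A diagonal matrix multiplies the middle monomial $z^{\kappa-1}$ by $\det^{\kappa-1}$. Hence $\varphi$ is well defined on $H_n$, and $\varphi(tz)=\lambda_f(t)\varphi(z)$ for all $t\in\T$.

Since $z^{\kappa-1}\equiv(z-p^na/D)^{\kappa-1}\pmod{p^n}$ and $\chi_D(p)=1$, we have
$$\varphi(z_D)\equiv c'\sqrt D\,L(f\otimes\chi_D,\kappa)\pmod{p^n},$$
with $c'\ne0$ independent of $D$ and $n$. Apply $\varphi$ to \eqref{eq:symbol} and let $n\to\infty$. Deligne's bound gives $\lambda_f(T_{\ell_0})\ne\ell_0+1$, and (1) follows.

Part (2) is contained in Lemma \ref{lem:two}. For (3), recall Tate's theorem \cite{Tat94} that a two-dimensional semisimple mod $2$ Galois representation unramified outside $2$ is trivial. Thus $\T$ is local, and any $f\in\cN_2$ satisfies
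$$\theta^{-1}f^\flat\equiv\sum_{m\ge1\text{ odd}}q^{m^2}\equiv\Delta\equiv 1/j$$
modulo the maximal ideal of $\Zb_2$. The field $\Q(\sqrt{-7})$ has class number one, and its $j$-invariant $-3375$ is odd. So $\lambda_f(t_{1,-7})$ is a unit, and hence so is $t_{1,-7}$. \qed

\section{Exceptional forms lie on curves}\label{sec:curves}

The aim of this section is the following theorem.

\begin{theorem}\label{thm:curves}
\begin{enumerate}
\item The ring $\T/I$ has Krull dimension at most two.
\item For each $k$, the degree $\delta(f)$ is bounded on the exceptional forms in $\cN_k$.
\end{enumerate}
\end{theorem}

\subsection{Completed homology}

Let $G=\PGL_2(\Z_p)$ and $\Lambda=\Z_p[[G]][1/p]$. For $n\ge2$, let $G_n\subset G$ be the isomorphic image of the principal congruence subgroup of level $p^n$ in $\SL_2(\Z_p)$. We call a $\Lambda$-module \emph{torsion} if it is torsion over the Noetherian domain $\Z_p[[G_2]]$. Let $\cV_k=\mathrm{Sym}^{k-2}\otimes\det^{1-k/2}$.

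\begin{lemma}\label{lem:count}
Let $Q$ be a finitely generated $\Lambda$-module.
\begin{enumerate}
\item Suppose $Q$ is torsion. Then $\dim\Hom_{G_n}(Q,\cV_k)=O(p^{2n})$ for fixed $k$, and $\sum_{k\le B}\dim\Hom_{G_n}(Q,\cV_k)=O(B)$ for fixed $n$.
\item Suppose $Q$ is not torsion. Then $\dim\Hom_{G_n}(Q,\cV_2)\gg p^{3n}$ for large $n$, and $\sum_{k\le B}\dim\Hom_G(Q,\cV_k)\gg B^2$ for large $B$. The latter remains true when $k$ is restricted to either even class modulo $4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Over $\Z_p[[G_r]][1/p]$, the module $Q$ is a quotient of a finite sum of cyclic torsion modules. So it suffices to bound kernels of one element $\alpha\in\Z_p[[G_r]]$ not divisible by $p$. By Harris's theorem (\cite{Har79}, \cite[Theorem 2.1]{BLLS14}), the kernel of $\alpha$ on the space $C(G_r/G_m,\mathbb F_p)$ of $\mathbb F_p$-valued functions has dimension $O(p^{2m})$.

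For the first bound take $r=2$. A lattice in $\Ind_{G_n}^{G_2}\cV_k$ reduces to a successive extension of $k-1$ copies of $C(G_2/G_n,\mathbb F_p)$, and the bound follows.

For the second take $r=n$. The polynomial functions on $G_n$ of degree at most $B$ in the matrix entries $a,b,c,d$ form the representation $\bigoplus_{j\le B}(\mathrm{Sym}^j)^{j+1}$. If $F$ is such a function with values in $\Z_p$, then $a^BF$ is an integer-valued polynomial of degree at most $2B$ in $(a-1)/p^n$, $b/p^n$, $c/p^n$. Expanding it in binomial coefficients shows that $F\bmod p$ factors through $G_n/G_m$ with $p^m\ll B$. So the kernel of $\alpha$ on these functions has dimension $O(B^2)$. Summing dyadically gives the claim.

(2) The group $G$ has no nontrivial finite normal subgroup, so $\Lambda$ is a prime ring \cite{AB07} and its ring of fractions is simple Artinian. Hence for some $a\geq1$ there is a map $Q^a\to\Lambda$ with torsion cokernel. Now apply (1) to the cokernel.
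\end{proof}

For $N'\mid N$, let $\Gamma=\Gamma_0(N')/\{\pm1\}$ and
$$M(N')=H_1(\Gamma,\Lambda)=\big(\varprojlim_n H_1(\Gamma,\Z_p[G/G_n])\big)[1/p].$$
The algebra $\T$ and the Atkin--Lehner involution $w_{N'}$ act on $M(N')$, commuting with each other and with $\Lambda$. As $\Gamma$ is virtually free, there is an exact sequence
$$0\to M(N')\to P_1\to P_0\to\Q_p[G/\overline\Gamma]\to0$$
with $P_0,P_1$ finitely generated projective. In particular $M(N')$ is finitely generated and torsion-free.

The closure $\overline\Gamma$ is open in $G$. By Lazard's theorem and Whitehead's lemmas, its $H^1$ and $H^2$ with values in any finite-dimensional continuous representation $\cV$ of $G$ vanish. Therefore
\begin{equation}\label{eq:hom}
\Hom_G(M(N'),\cV)=H^1(\Gamma,\cV).
\end{equation}
Take $\cV=\Ind_{G'}^G\cV_k$ with $G'$ open. By the Eichler--Shimura isomorphism, the right side consists over $\Qb_p$ of an Eisenstein part, of dimension at most the number of cusps, and of two copies of the vectors of level $K_0(N')G'$ in each automorphic representation $\pi_f$, $f\in\cN_k$. On the latter, $\T$ acts by $\lambda_f$. In particular $\T$ acts faithfully on $M=M(N)$. For an ideal $\mathfrak b\subset\T$, replacing $M(N')$ by $M(N')/\mathfrak bM(N')$ in \eqref{eq:hom} selects the eigenforms which kill $\mathfrak b$.

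We call $\mathfrak b$ \emph{small} if $M/\mathfrak bM$ is torsion. By Theorem \ref{thm:heegner}(2), the space $\Hom_{G_n}(M/JM,\cV_2)$ is Eisenstein, so its dimension is $O(p^{2n})$. By Lemma \ref{lem:count}(2), the ideal $J$ is small.

\subsection{Changing the prime}

\begin{proposition}\label{prop:small}
The ideal $I$ is small.
\end{proposition}

\begin{proof}
Let $\mathrm W(R)$ be the assertion that there are $O(B)$ exceptional newforms of level dividing $R$ and weight at most $B$. This assertion does not refer to any prime. By Corollary \ref{cor:ideal} and Lemma \ref{lem:count}(1),
\begin{equation}\label{eq:step1}
I\text{ is small for }(N,p)\ \Longrightarrow\ \mathrm W(Np^c)\text{ for all }c.
\end{equation}
We claim that also
\begin{equation}\label{eq:step2}
\mathrm W(N)\ \Longrightarrow\ I\text{ is small for }(N,p).
\end{equation}
Suppose $I$ is not small, and let $N'\mid N$ be minimal such that $M(N')/IM(N')$ is not torsion. For some sign $\eta$, the $\eta$-eigenspace of $w_{N'}$ on this module is not torsion. Apply Lemma \ref{lem:count}(2) to it, using the weights $k\leq B$ with $(-1)^{k/2}\eta=1$. We obtain spaces of total dimension $\gg B^2$.

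The Eisenstein series contribute $O(B)$ to this total. The oldforms contribute $O(B)$ by the minimality of $N'$, and the forms killing $J$ contribute $O(B)$ because $J$ is small. What remains comes from newforms of level $N'$ and root number $+1$ which kill $I$ but not $J$. They are exceptional by Corollary \ref{cor:ideal}. So $\mathrm W(N)$ fails, which proves \eqref{eq:step2}.

Theorem \ref{thm:heegner}(3) and \eqref{eq:step1} give $\mathrm W(2^c)$ for all $c$. Applying \eqref{eq:step2} and \eqref{eq:step1} to one odd prime at a time gives $\mathrm W(R)$ for every $R$. One more application of \eqref{eq:step2} finishes the proof.
\end{proof}

\subsection{The proof of Theorem \ref{thm:curves}}

(1) Let $\mathfrak P$ be a minimal prime of $\T$, and choose $t\ne0$ with $t\mathfrak P=0$. Then $tM$ is a nonzero submodule of $M$ and a quotient of $M/\mathfrak PM$. So $\mathfrak P$ is not small, and $I\not\subset\mathfrak P$. It remains to show that $\dim\T/\mathfrak P\le3$.

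There are boundedly many CM forms of level dividing $N$ in each weight. By Lemma \ref{lem:count}(2), some non-CM form $f$ kills $\mathfrak P$. Newton--Thorne \cite{NT23} prove that $H^1_f(\Q,\ad^0\rho_f)=0$. By Poitou--Tate duality we also have $H^1_f(\Q,\ad^0\rho_f(1))=0$. Moreover $H^0(\Q_\ell,\ad^0\rho_f(1))=0$ for every $\ell$, because the local components of $\pi_f$ are generic. Hence $H^2(\Z[1/Np],\ad^0\rho_f)=0$, and the Euler characteristic formula gives $\dim H^1(\Z[1/Np],\ad^0\rho_f)=2$. This space contains the tangent space of $\T[1/p]$ at $\lambda_f$, so $\dim\T/\mathfrak P\le3$.

(2) Let $f\in\cN_k$ be exceptional, let $p^a$ be the power of $p$ in its level, and put $n=\lceil a/2\rceil$. We may assume that $a$ is large.

A translate of the new vector of $\pi_{f,p}$ is fixed by all matrices in $G$ which are diagonal modulo $p^n$, and its Kirillov function is nowhere zero on $p^{-n}\Z_p^\times$. Its translates under the upper unipotent subgroup of $G$ therefore span at least $p^{n-1}(p-1)$ dimensions, and they are fixed by $G_n$. All Galois conjugates of $f$ are exceptional \cite{Shi77}. So Proposition \ref{prop:small} and Lemma \ref{lem:count}(1) give
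\begin{equation}\label{eq:degree}
[\Q(f):\Q]\ll p^n.
\end{equation}

On the other hand, $\Q(f)$ has a large cyclotomic subfield, as observed by Brumer \cite{Bru95}. We recall why. The local Langlands parameter of $\pi_{f,p}$ maps inertia to a finite subgroup of $\SL_2(\C)$, with traces in $\Q(f)$. As $a$ is large, this subgroup is large, hence cyclic or binary dihedral. So the parameter is a sum of two characters or is induced from a character of a quadratic extension. Let $\xi$ be such a character, defined on $E^\times$ with $[E:\Q_p]\le2$, and let $p^s$ be the $p$-part of its order on $\cO_E^\times$. Then $\xi$ is trivial on $1+p^{s+2}\cO_E$, so $a\le2s+O(1)$. Some element of inertia has trace $\zeta_{p^s}+\zeta_{p^s}^{-1}$. Thus
$$[\Q(f)\cap\Q(\mu_{p^\infty}):\Q]\gg p^n.$$
Together with \eqref{eq:degree}, this bounds $\delta(f)$. \qed

\section{Divisibility of Hecke eigenvalues}\label{sec:div}

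The next statement is a weak form of the folklore conjecture that no holomorphic cusp form is magnetic \cite{PZ20}. For $f=\Delta$, much more is proved in \cite{Ord26}. Our proof uses an auxiliary polynomial, in the spirit of the holonomy bounds of Calegari--Dimitrov--Tang \cite{CDT25}.

\begin{proposition}\label{prop:div}
Let $f$ be a newform of weight $k\ge12$. Then $a_\ell(f)/\ell^5\notin\Zb$ for infinitely many primes $\ell$.
\end{proposition}

\begin{proof}
Suppose not. Let $S$ be an even integer divisible by the level and by all primes with $a_\ell(f)/\ell^5\notin\Zb$. Then $g=\sum_{(n,S)=1}a_n(f)q^n$ is a nonzero cusp form for some $\Gamma=\Gamma_0(R)$. Let $\cO$ be the ring of integers of $\Q(f)$. Since $k-1\ge10$, the Hecke recursion shows that
$$g_m=\theta^{-m}g\in\cO[[q]]\qquad(1\le m\le5).$$
All implied constants below depend only on $g$.

\emph{Algebraic independence.} Let $F_j(z)=\int_{i\infty}^zg(w)w^j\,dw$ for $0\le j\le k-2$. The group $\Gamma$ acts on the points $(z,F_0(z),\dots,F_{k-2}(z))$ through a homomorphism $\Gamma\to\mathrm{Sym}^{k-2}\rtimes\SL_2(\C)$. By Eichler--Shimura, the period cocycle of $g$ is not a coboundary. Since $\mathrm{Sym}^{k-2}$ is irreducible, the image is Zariski dense. The target acts transitively on $\mathbb P^1\times\C^{k-1}$, so $z,F_0,\dots,F_{k-2}$ are algebraically independent. Now $g_m$ is a nonzero multiple of $\int_{i\infty}^zg(w)(z-w)^{m-1}dw$. Hence $g_1,\dots,g_5$ are algebraically independent.

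\emph{A zero estimate.} Let $h$ be a nonzero polynomial of degree at most $B$ in $g_1,\dots,g_5$. It lies in the span of the monomials $z^aF^\alpha$ with $a\le4B$ and $|\alpha|\le B$, a space of dimension $r=O(B^k)$. This space is stable under the weight $-4B$ action of $\Gamma$. It has a filtration whose graded pieces are representations of $\SL_2$, so its determinant is trivial. Its Wronskian is therefore a nonzero modular form of weight $r(r-1)-4Br$. It is holomorphic at the cusps, since the $F_j$ and their derivatives grow at most polynomially there. Computing the Wronskian in a basis containing $h$, and using the valence formula, we obtain
\begin{equation}\label{eq:zero}
\operatorname{ord}_qh=O(B^{2k}).
\end{equation}

\emph{The auxiliary polynomial.} Put $t=\lceil B^{1.1}\rceil$. Only odd exponents occur in $g$, so $(1-\theta)^jg\in2^j\cO[[q]]$ and, $2$-adically,
$$g_m=\sum_{j\ge0}\binom{m+j-1}{j}(1-\theta)^jg.$$
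Hence every monomial of degree at most $B$ in the $g_m$ is congruent modulo $2^t$ to an element of $\cO[[q]]$ which is a sum of quasimodular forms for $\Gamma$ of weights at most $kB+2t$. Such elements form a $\Z$-module of rank $O(t^3)$, and so fall into $2^{O(t^4)}$ classes modulo $2^t$.

There are at least $B^5/120$ monomials, while $t^4=O(B^{4.4})$. For large $B$, the pigeonhole principle gives a nonzero polynomial $h$ in the $g_m$, with coefficients in $\{0,\pm1\}$, such that $h\in2^t\cO[[q]]$. Some conjugate of its first nonzero Fourier coefficient has absolute value at least $2^t$. But by \eqref{eq:zero} and the polynomial growth of the $a_n(f)$, all these conjugates have absolute value at most $\exp(O(B\log B))$. This is a contradiction.
\end{proof}

\section{Hecke fields along curves}\label{sec:rigid}

\subsection{Main theorem}

\begin{theorem}\label{thm:rigid}
Let $A$ be a curve. Let $\cK$ be a set of weights such that, for each $k\in\cK$, there is an infinite set $B_k\subset\cN_k$ of non-CM forms $f$ for which $\lambda_f$ factors through $A$ and $\delta(f)$ is at most a constant $\delta_k$. Then $\cK$ is finite.
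\end{theorem}

We assume throughout that $\cK$ is infinite. Write $\mu=\mu_{p^\infty}$, and let $b_\ell\in A$ be the image of $T_\ell$, for $\ell\nmid Np$. Fix a finite set $\Sigma_0$ of such primes whose $b_\ell$ topologically generate $A$. Fix $u$ in the maximal ideal such that $A$ is finite over $\Z_p[[u]]$. A \emph{point} of $A$ is a continuous homomorphism to $\Zb_p$. A nonzero element of $A$ vanishes at only finitely many points.

We will use the following theorem of Ax \cite[Theorem 3]{Ax71}. Let $\mathcal D$ be a set of derivations of a field of characteristic zero, with field of constants $C$. Suppose that $\partial y_\nu=\partial z_\nu/z_\nu$ for all $\partial\in\mathcal D$ and $1\le\nu\le n$, and that no nontrivial monomial in the $z_\nu$ lies in $C$. Then
\begin{equation}\label{eq:ax}
\trdeg_CC(y_1,\dots,y_n,z_1,\dots,z_n)\ge n+\operatorname{rank}(\partial y_\nu)_{\partial,\nu}.
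\end{equation}

\subsection{Hecke operators as functions of roots of unity}\label{sec:one}

Fix $k\in\cK$ and a nonprincipal ultrafilter on $B_k$; the words ``almost all $f$'' refer to it. Let $\Omega$ be the corresponding ultrapower of $\Qb_p$. The points $\lambda_f$ give an injection $\iota_k:A\to\Omega$.

The ultrapower of $\mu$ is a divisible $\Z_p$-module with torsion submodule $\mu$. Write it as $\mu\times V$, where $V\subset\Omega^\times$ is a $\Q_p$-vector space, written multiplicatively.

Let $\cO$ be the ring of integers of any finite extension of $\Q_p$. Monsky \cite{Mon81} proves that the zeros in $\mu^e$ of a nonzero element of $\cO[[U_1-1,\dots,U_e-1]]$ lie in finitely many sets of the form $\prod U_i^{s_i}=\zeta$, with $0\neq s\in\Z_p^e$ and $\zeta\in\mu$. Consequently, if $U_1,\dots,U_e\in V$ are independent over $\Q_p$, then
\begin{equation}\label{eq:monsky}
\text{the evaluation map }\cO[[U-1]]\to\Omega\text{ is injective.}
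\end{equation}
In particular, the subring $\Qb_p[V]\subset\Omega$ is the group algebra of $V$.

\begin{lemma}\label{lem:poly}
Each $\iota_k(b_\ell)$ is algebraic over $\Qb_p(V)$. Its minimal polynomial has the form
$$P_{k,\ell}(Y)=Y^n+\sum_{i=1}^n\Big(\sum_{g\in V}c_{i,g}\,g\Big)Y^{n-i},\qquad n\le\delta_k,$$
with finitely many nonzero $c_{i,g}$. Moreover:
\begin{enumerate}
\item $\ell^{i(k/2-1)}c_{i,g}\in\Zb$;
\item every conjugate of $c_{i,g}$ has complex absolute value at most $2^n(2\sqrt\ell)^i$;
\item $c_{i,g}\ne0$ if and only if $c_{i,g^{-1}}\ne0$;
\item the $c_{i,g}$, for all $\ell$, lie in one finite extension of $\Q(\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\beta=\sum_{0\le j<p^{m-1}(p-1)}x_j\zeta_{p^m}^j$ with $x_j\in\Z$, then the mean square of the absolute values of its conjugates is at least $\sum x_j^2/(p-1)$. So an integer of $\Q(\mu)$ with bounded conjugates is a sum of boundedly many elements of $\pm\mu$. (This is the simplest case of Loxton's theorem \cite{Lox72}.)

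Apply this to the coefficients of the minimal polynomial $Q_f$ of $a_\ell(f)$ over $\Q(\mu)$. We find that $\ell^{k/2-1}\iota_k(b_\ell)$ is a root of a monic polynomial $Q\in\Z[\mu][V][Y]$ of degree at most $\delta_k$, which specializes to $Q_f$ for almost all $f$. The ring $\Zb[V]$ is integrally closed, and irreducibility over $\Qb(V)$ implies irreducibility over $\Qb_p(V)$. This proves the first assertions and (1).

Let $g_1,\dots,g_r$ be a basis of a finitely generated subgroup of $V$ over which $Q$ is defined. Along the ultrafilter, the order of any nontrivial monomial in the $g_j(f)$ tends to infinity. By Weyl's criterion, the conjugates of $(g_1(f),\dots,g_r(f))$, under automorphisms with prescribed restriction to a fixed cyclotomic field, become equidistributed in $(S^1)^r$. All conjugates of $a_\ell(f)$ are real and satisfy Deligne's bound. Hence, after applying any automorphism of $\Qb$ to the $c_{i,g}$ and any unitary character to $V$, all roots of $P_{k,\ell}$ lie in $[-2\sqrt\ell,2\sqrt\ell]$. So the conjugated $c_{i,g}$ are the Fourier coefficients of real functions bounded by $2^n(2\sqrt\ell)^i$. This gives (2) and (3).

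The construction of $Q$ applies to any integral linear combination of the $b_\ell$. By the primitive element theorem, the field $F$ generated over $\Q(\mu)(V)$ by all the $\iota_k(b_\ell)$ has degree at most $\delta_k$. Then $F\cap\Qb$ is finite over $\Q(\mu)$, and $F$ is linearly disjoint from $\Qb$ over $F\cap\Qb$. So all $c_{i,g}$ lie in $F\cap\Qb$, which proves (4).
\end{proof}

We call $\{g:c_{i,g}\ne0\text{ for some }i\}$ the \emph{support} of $b_\ell$. If $\iota_k(b_\ell)$ is algebraic over $\Qb(V')$ for a $\Q$-subspace $V'\subset V$, then its support lies in $V'$, since $V'$ is a direct summand.

Let $U_1,\dots,U_e\in V$ be independent over $\Q_p$, with $\Z_p$-span $U^{\Z_p}$ containing the supports for $\ell\in\Sigma_0$. Let $\cO$ contain the corresponding $c_{i,g}$. Define
\begin{equation}\label{eq:R}
R=\text{the image of the evaluation map }(A\otimes_{\Z_p}\cO)[[U-1]]\to\Omega.
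\end{equation}
This is a complete Noetherian local domain. It is topologically generated over $\cO[[U-1]]$ by finitely many integral elements, so it is finite over $\cO[[U-1]]$.

\begin{lemma}\label{lem:nonint}
Suppose that $k\ge12$ and that all supports lie in a finite-dimensional $\Q_p$-subspace $V'\subset V$. Then for infinitely many $\ell$, the element $\ell^{k/2-6}\iota_k(b_\ell)$ is not integral over $\Zb[V]$.
\end{lemma}

\begin{proof}
Form $R$ using a suitable basis $U$ of $V'$. The kernel of the map in \eqref{eq:R} is finitely generated. So for almost all $f$, evaluation at $f$ factors through $R$. Fix such an $f$, and extend this evaluation to a homomorphism from the integral extension $R[\Zb,V']$ to $\Qb_p$. It maps $\Zb[V']$ into $\Zb$. If $\ell^{k/2-6}\iota_k(b_\ell)$ is integral over $\Zb[V]$, then it is integral over $\Zb[V']$, and therefore $a_\ell(f)/\ell^5\in\Zb$. Now apply Proposition \ref{prop:div}.
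\end{proof}

\subsection{The transcendence degree}

\begin{lemma}\label{lem:trdeg}
Two of the $b_\ell$ are algebraically independent over $\Q$.
\end{lemma}

\begin{proof}
As $A$ is not finite over $\Z_p$, some $b=b_{\ell_0}$ is transcendental. Suppose that all $b_\ell$ are algebraic over $\Q(b)$. Fix $k\in\cK$, and view $A$ inside $\Omega$. Let $W\subset V$ be the finitely generated group spanned by the support of $b$. Then all supports lie in $W\otimes\Q$. We claim that for all sufficiently large $\ell$ and all $j\in\Z$,
\begin{equation}\label{eq:gauss}
\ell^jb_\ell\text{ is integral over }\Zb[V]\iff\ell^jb_\ell\text{ is integral over the local ring }\Z[b]_{(\ell)}.
\end{equation}

For a place $\lambda\mid\ell$ of $\Qb$, consider the valuations $w$ of the algebraic closure of $\Qb(W)$ which extend the $\lambda$-adic Gauss valuation of $\Qb(W)$. They restrict to the Gauss valuation on $\Qb(W\otimes\Q)$. By Lemma \ref{lem:poly}(1), the left side of \eqref{eq:gauss} says that $w(\ell^jb_\ell)\ge0$ for all such $\lambda$ and $w$.

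By Ostrowski's theorem, an absolutely irreducible polynomial stays irreducible modulo every place of large residue characteristic. Apply this to $P_{k,\ell_0}$, whose coefficients are not all constant. For large $\ell$, we see that $b$ is $w$-integral with transcendental residue. In other words, $w$ extends the Gauss valuation of $\Qb(b)$.

Let $F_0$ be the algebraic closure of $\Qb(b)$ in $\Qb(W,b)$. It is finite over $\Qb(b)$. By Ostrowski's theorem again, for large $\ell$ the Gauss valuation of $\Qb(b)$ has only one extension to $F_0$. The absolute Galois group of $\Qb(W,b)$ surjects onto that of $F_0$. Therefore every extension of this Gauss valuation to the algebraic closure of $\Qb(b)$ is the restriction of some $w$. This proves \eqref{eq:gauss}.

The right side of \eqref{eq:gauss} does not depend on $k$. Take $k'\in\cK$ with $k'\ge k+10$. By Lemma \ref{lem:poly}(1) in weight $k$, and \eqref{eq:gauss} in both weights, the element $\ell^{k'/2-6}\iota_{k'}(b_\ell)$ is integral for all large $\ell$. This contradicts Lemma \ref{lem:nonint}.
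\end{proof}

\subsection{A multiplicative coordinate}

\begin{lemma}\label{lem:line}
For each $k\in\cK$, all supports lie on one $\Q_p$-line in $V$, and all $c_{i,g}$ lie in one number field.
\end{lemma}

\begin{proof}
Let $\Sigma\supset\Sigma_0$ be a finite set of primes containing two as in Lemma \ref{lem:trdeg}. Let $W$ be the group generated by their supports, and let $r$ be its rank. Choose a basis $U_1,\dots,U_e$ of the $\Q_p$-span of $W$ with $W\subset U^{\Z_p}$, and form $R$.

Extend the derivations $\partial_i=U_i\,\partial/\partial U_i$ to $\Frac(R)(y_1,\dots,y_e)$, where the $y_j$ are indeterminates and $\partial_iy_j$ is $1$ if $i=j$ and $0$ otherwise. The vector $(\partial_iu)_i$ is nonzero, because $u$ is not algebraic over $\Q_p$. Let $\mathcal D$ be the space of $\Frac(R)$-linear combinations of the $\partial_i$ which kill $u$, and let $C$ be its field of constants. Each element of $\mathcal D$ maps $R$ into a finite $R$-module, so it is continuous on $R$. Hence it kills $\Z_p[[u]]$, and $A\subset C$.

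A monomial $U^s$ lies in $C$ exactly when $s$ is proportional to $(\partial_iu)_i$, and then $\sum s_iy_i\in C$ as well. So $V_0=U^{\Z_p}\cap C$ lies on a $\Q_p$-line. Let $r_0$ be the rank of $W\cap V_0$.

Apply \eqref{eq:ax} to $r-r_0$ elements of $W$ which are independent modulo $V_0$. Their logarithms are $\Z_p$-linear forms in the $y_j$, and the rank term equals $e-1$. The logarithms contribute at most $e$ to the transcendence degree, and at most $e-1$ if $V_0\ne1$. Thus
$$\trdeg_CC(W)\ge\begin{cases}r-1,&V_0=1,\\ r-r_0,&V_0\ne1.\end{cases}$$
On the other hand, let $F\subset C$ be the field generated over $\Q$ by $W\cap V_0$ and the $b_\ell$, $\ell\in\Sigma$. It is algebraic over $\Q(W)$, so
$$\trdeg_CC(W)\le r-\trdeg_\Q F.$$
Since $\trdeg_\Q F\ge2$, we must have $V_0\ne1$ and $\trdeg_\Q F\le r_0$. So the $b_\ell$, $\ell\in\Sigma$, are algebraic over $\Q(W\cap V_0)$, and their supports lie on a line. Enlarging $\Sigma$ proves the first claim.

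Write the line as $X^{\Q_p}$, and form $R$ with $e=1$ and $U_1=X$, replacing $X$ by a root if necessary. The field $F'=\Frac(R)(X^{\Q_p})$ is finite over $\Frac(\cO[[X-1]])(X^{\Q_p})$. By \eqref{eq:monsky}, the latter is linearly disjoint from $\Qb_p$ over $\Frac\cO$. So $E=F'\cap\Qb_p$ is finite over $\Q_p$, and it contains all $c_{i,g}$, as in the proof of Lemma \ref{lem:poly}(4).

Let $L/\Q(\mu)$ be the finite extension given by that lemma. Since $\Q(\mu)$ is totally ramified at $p$, every number field inside $L\cap E$ has degree at most $[L:\Q(\mu)][E:\Q_p]$. So $L\cap E$ is a number field.
\end{proof}

From now on, $X_k$ denotes the generator $X$ just chosen. We let $R_k$ be the ring \eqref{eq:R} formed with $X_k$ and with a ring $\cO_k$ containing all $c_{i,g}$. It contains $A$ and is finite over $\cO_k[[X_k-1]]$. Points of $R_k$ are always taken to be $\cO_k$-linear.

\subsection{Comparing different weights}

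\begin{lemma}\label{lem:common}
After replacing $\cK$ by an infinite subset, for any $k,k'\in\cK$ there are infinitely many points of $A$ which extend both to $R_k$ and to $R_{k'}$.
\end{lemma}

\begin{proof}
Over a finite normal extension $A'$ of $A$, the pseudo-representation comes from a Galois representation on a finite module, which is projective over $A'[1/p]$. By Sen's theorem \cite{Sen88}, the square of the difference of its Hodge--Tate--Sen weights is a rigid analytic function. Its characteristic polynomial $H(Y)$ over the open $u$-disc is monic, and $H((k-1)^2)$ vanishes at $\lambda_f(u)$ for all $f\in B_k$. Discarding finitely many weights, we may assume that $H((k-1)^2)$ is not identically zero. It then has finitely many zeros in each closed subdisc. So $|\lambda_f(u)|_p\to1$ along $B_k$.

Let $\Phi(Y)=Y^n+\sum_i\alpha_iY^{n-i}$ be the minimal polynomial of $u$ over $\cO_k[[X_k-1]]$. By the preceding paragraph, some $\alpha_i$ has Gauss norm $1$. Let $u_0\in\Zb_p$ have absolute value less than $1$ but sufficiently close to $1$. Then the power series $\Phi(u_0)$ has Gauss norm larger than $|u_0|_p^n$. Its value at $X_k=1$ has absolute value $|u_0|_p^n$, because $u$ lies in the maximal ideal of $R_k$. By Weierstrass preparation, $\Phi(u_0)$ has a zero. Hence $R_k$ has a point at which $u=u_0$.

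There is an integer $m$ such that at most $m$ points of $A$ lie over any value of $u$. So among any $m+1$ weights, two have infinitely many points in common. Ramsey's theorem finishes the proof.
\end{proof}

Let $k_1$ be the least element of $\cK$.

\begin{lemma}\label{lem:translate}
For each $k\in\cK$, the line $X_k^{\Q_p}$ can be reparametrized so that the following holds. There is a homomorphism $\tau_k:\Q_p\to\Qb_p^\times$, of the form $s\mapsto\exp(sx_k)$ near $0$, such that $P_{k,\ell}$ is obtained from $P_{k_1,\ell}$, for every $\ell$, by the substitution $X_{k_1}^s\mapsto\tau_k(s)X_k^s$.
\end{lemma}

\begin{proof}
Choose a common point as in Lemma \ref{lem:common}, with $u=u_0$. Avoiding finitely many points, we may assume that $A$ is \'etale over the $u$-disc there, that $R_k$ and $R_{k_1}$ are \'etale over their $X$-discs, and that $du/dX\ne0$ on both. Taylor expansion in $z=u-u_0$ then gives embeddings of $R_k$ and $R_{k_1}$ into $\Qb_p[[z]]$ which agree on $A$. Extend them to the elements $X^s$, $s\in\Q_p$, with values in an algebraic closure of $\Qb_p((z))$. The logarithmic derivative of $X_k^s$ is $sh_k$, for a nonzero power series $h_k$.

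Suppose that $h_k/h_{k_1}\notin\Q_p$. Take two algebraically independent $b_\ell$. In each of the two weights, choose a basis of the group generated by their supports, giving $n$ elements in all. No nontrivial monomial in these elements is constant, and their logarithms are constant multiples of two fixed series. By \eqref{eq:ax}, the $n$ elements have transcendence degree at least $n-1$. But the two $b_\ell$ are algebraic over the field generated by either basis, so this degree is at most $n-2$.

Thus we may reparametrize so that $h_k=h_{k_1}$. Then $\tau_k(s)=X_{k_1}^s/X_k^s$ is constant, and evaluating at $z=0$ shows that it has the stated form. The $X_k^s$ have distinct logarithmic derivatives $sh_k$, so they are linearly independent over $\Qb_p$. Both $P_{k,\ell}$ and $P_{k_1,\ell}$ are therefore the minimal polynomial of $b_\ell$ over $\Qb_p(X_k^{\Q_p})$, and they coincide.
\end{proof}

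\subsection{The proof of Theorem \ref{thm:rigid}}

Let $c_{\ell,i,s}$ be the coefficient of $X_{k_1}^sY^{n-i}$ in $P_{k_1,\ell}$, and let $S_\ell\subset\Q_p$ be the set of exponents which occur. By Lemma \ref{lem:translate}, the corresponding coefficient in weight $k$ is $\tau_k(s)c_{\ell,i,s}$. In particular $\tau_k(s)$ is algebraic for $s\in S_\ell$. For a place $\lambda\mid\ell$, normalize $v_\lambda(\ell)=1$.

Let $k\ge k_1+10$. Compare Lemma \ref{lem:nonint} in weight $k$ with Lemma \ref{lem:poly}(1) in weight $k_1$. For infinitely many $\ell$, we find $s\in S_\ell$ and $\lambda\mid\ell$ such that
\begin{equation}\label{eq:growth}
v_\lambda(\tau_k(s))<-\Big(\frac{k-k_1}2-5\Big)\le0.
\end{equation}

Fix $k_2\in\cK$ with $k_2\ge k_1+10$, and put $\tau=\tau_{k_2}$. By \eqref{eq:growth}, the values of $\tau$ on $\bigcup_\ell S_\ell$ involve infinitely many primes. So $x_{k_2}\ne0$, and $\bigcup_\ell S_\ell$ spans an infinite-dimensional $\Q$-vector space.

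The $p$-adic six exponentials theorem \cite{Ser66} states that if $x,x'$ are $\Q$-linearly independent, and so are $s_1,s_2,s_3$, then one of the numbers $\exp(s_jx)$, $\exp(s_jx')$ is transcendental, provided the series converge. Apply it to small integer multiples of three independent exponents. We obtain $x_k=r_kx_{k_2}$ with $r_k\in\Q$. Hence
\begin{equation}\label{eq:power}
\tau_k(s)=\tau(s)^{r_k}\quad\text{up to roots of unity.}
\end{equation}

By Lemma \ref{lem:line}, all coefficients in weights $k_1$ and $k_2$ lie in one Galois number field $L_0$. By Lemma \ref{lem:poly}, each nonzero coefficient for the prime $\ell$, multiplied by a bounded power of $\ell$, is an integer of $L_0$ of norm $\ell^{O(1)}$. Therefore $v_\lambda(\tau(s))$ is bounded, uniformly in $\ell$, $\lambda\mid\ell$ and $s\in S_\ell$. With \eqref{eq:growth} and \eqref{eq:power}, this shows that
$$|r_k|\to\infty\quad\text{as }k\to\infty\text{ in }\cK.$$

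Now fix $\ell$ and $s\in S_\ell$, and let $v\nmid\ell$ be a finite or infinite place of $L_0$. By Lemma \ref{lem:poly}(1) and (2), the numbers $|\tau(s)|_v^{r_k}$ are bounded above independently of $k$. (The degree of $P_{k,\ell}$ does not depend on $k$.) By Lemma \ref{lem:poly}(3), the same holds with $-s$ in place of $s$. Since $r_k$ is unbounded, we conclude that
$$|\tau(s)|_v=1\quad\text{for all }v\nmid\ell.$$
In particular, every complex conjugation of $L_0$ sends $\tau(s)$ to its inverse.

Suppose that $\ell$ is unramified in $L_0$ and that its Frobenius class is that of complex conjugation. Then each $\lambda\mid\ell$ is fixed by some complex conjugation, so $v_\lambda(\tau(s))=0$ as well. Thus $\tau(s)$ is a root of unity, and $s=0$. For such $\ell$, the irreducible polynomial $P_{k_1,\ell}$ has constant coefficients, so $b_\ell$ is algebraic over $\Q$.

The algebraic closure of $\Q_p$ in $\Frac A$ has finite degree. So infinitely many $f\in B_{k_1}$ induce the same homomorphism on the elements of $A$ algebraic over $\Q_p$. These forms have the same $a_\ell(f)$ for all $\ell$ as above, which is a set of positive density. They do not have CM, so by Rajan's theorem \cite{Raj98} they are twists of one another. The twisting characters have order at most two and are unramified outside $Np$, and there are only finitely many such characters. This contradiction proves the theorem. \qed

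\subsection{The proof of Theorem \ref{thm:main}}

Suppose that $\cN_k$ contains infinitely many exceptional non-CM forms for infinitely many $k$. By Corollary \ref{cor:ideal}, they all kill $I$. There are finitely many primes minimal over $I$. So one of them, say $\mathfrak P$, is killed by infinitely many of these forms in each of infinitely many weights. The ring $\T/\mathfrak P$ has infinitely many points, so it is a curve by Theorem \ref{thm:curves}(1). By Theorem \ref{thm:curves}(2), the degree $\delta(f)$ is bounded on these forms in each weight. This contradicts Theorem \ref{thm:rigid}. \qed

\begin{thebibliography}{BLLS14}

\bibitem[AB07]{AB07} K. Ardakov and K. Brown. Primeness, semiprimeness and localisation in Iwasawa algebras. \emph{Trans. Amer. Math. Soc.} 359 (2007).

\bibitem[Ax71]{Ax71} J. Ax. On Schanuel's conjectures. \emph{Ann. of Math.} 93 (1971).

\bibitem[BDP13]{BDP13} M. Bertolini, H. Darmon and K. Prasanna. Generalized Heegner cycles and $p$-adic Rankin $L$-series. \emph{Duke Math. J.} 162 (2013).

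\bibitem[BF18]{BF18} O. Balkanova and D. Frolenkov. Non-vanishing of automorphic $L$-functions of prime power level. \emph{Monatsh. Math.} 185 (2018).

\bibitem[BLLS14]{BLLS14} N. Bergeron, P. Linnell, W. L\"uck and R. Sauer. On the growth of Betti numbers in $p$-adic analytic towers. \emph{Groups Geom. Dyn.} 8 (2014).

\bibitem[Bru95]{Bru95} A. Brumer. The rank of $J_0(N)$. \emph{Ast\'erisque} 228 (1995).

\bibitem[CDT25]{CDT25} F. Calegari, V. Dimitrov and Y. Tang. Arithmetic holonomy bounds and effective Diophantine approximation. arXiv:2510.04156.

\bibitem[CE09]{CE09} F. Calegari and M. Emerton. Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms. \emph{Ann. of Math.} 170 (2009).

\bibitem[Cor02]{Cor02} C. Cornut. Mazur's conjecture on higher Heegner points. \emph{Invent. Math.} 148 (2002).

\bibitem[Eme11]{Eme11} M. Emerton. $p$-adic families of modular forms (after Hida, Coleman, and Mazur). \emph{Ast\'erisque} 339 (2011).

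\bibitem[FH95]{FH95} S. Friedberg and J. Hoffstein. Nonvanishing theorems for automorphic $L$-functions on $\mathrm{GL}(2)$. \emph{Ann. of Math.} 142 (1995).

\bibitem[FP15]{FP15} C. Fuchs and D. H. Pham. The $p$-adic analytic subgroup theorem revisited. \emph{$p$-Adic Numbers Ultrametric Anal. Appl.} 7 (2015).

\bibitem[Fu24]{Fu24} W. Fu. Sharp bounds for multiplicities of Bianchi modular forms. \emph{Ann. of Math.} 200 (2024).

\bibitem[Gre85]{Gre85} R. Greenberg. On the critical values of Hecke $L$-functions for imaginary quadratic fields. \emph{Invent. Math.} 79 (1985).

\bibitem[Gre94]{Gre94} R. Greenberg. Elliptic curves and $p$-adic deformations. In \emph{Elliptic curves and related topics}, CRM Proc. Lecture Notes 4, 1994.

\bibitem[GZ86]{GZ86} B. Gross and D. Zagier. Heegner points and derivatives of $L$-series. \emph{Invent. Math.} 84 (1986).

\bibitem[Har79]{Har79} M. Harris. $p$-adic representations arising from descent on abelian varieties. \emph{Compositio Math.} 39 (1979); correction, 121 (2000).

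\bibitem[Hid11]{Hid11} H. Hida. Hecke fields of analytic families of modular forms. \emph{J. Amer. Math. Soc.} 24 (2011).

\bibitem[IS00]{IS00} H. Iwaniec and P. Sarnak. The non-vanishing of central values of automorphic $L$-functions and Landau--Siegel zeros. \emph{Israel J. Math.} 120 (2000).

\bibitem[Kat04]{Kat04} K. Kato. $p$-adic Hodge theory and values of zeta functions of modular forms. \emph{Ast\'erisque} 295 (2004).

\bibitem[KL16]{KL16} D. Kriz and C. Li. Heegner points at Eisenstein primes and twists of elliptic curves. arXiv preprint, 2016.

\bibitem[KL19]{KL19} D. Kriz and C. Li. Goldfeld's conjecture and congruences between Heegner points. \emph{Forum Math. Sigma} 7 (2019).

\bibitem[KoL89]{KoL89} V. Kolyvagin and D. Logachev. Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties. \emph{Algebra i Analiz} 1 (1989).

\bibitem[KW09]{KW09} C. Khare and J.-P. Wintenberger. Serre's modularity conjecture (I). \emph{Invent. Math.} 178 (2009).

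\bibitem[Lox72]{Lox72} J. Loxton. On the maximum modulus of cyclotomic integers. \emph{Acta Arith.} 22 (1972).

\bibitem[LZZ18]{LZZ18} Y. Liu, S. Zhang and W. Zhang. A $p$-adic Waldspurger formula. \emph{Duke Math. J.} 167 (2018).

\bibitem[Mar12]{Mar12} S. Marshall. Bounds for the multiplicities of cohomological automorphic forms on $\mathrm{GL}_2$. \emph{Ann. of Math.} 175 (2012).

\bibitem[Mon81]{Mon81} P. Monsky. On $p$-adic power series. \emph{Math. Ann.} 255 (1981).

\bibitem[NT23]{NT23} J. Newton and J. Thorne. Adjoint Selmer groups of automorphic Galois representations of unitary type. \emph{J. Eur. Math. Soc.} 25 (2023).

\bibitem[Ord26]{Ord26} \emph{A positive proportion of primes are ordinary for Ramanujan's discriminant.} arXiv:2612.16169.

\bibitem[PZ20]{PZ20} V. Pa\c{s}ol and W. Zudilin. Magnetic (quasi-)modular forms. arXiv:2009.14609.

\bibitem[Raj98]{Raj98} C. S. Rajan. On strong multiplicity one for $\ell$-adic representations. \emph{Internat. Math. Res. Notices} (1998).

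\bibitem[Roh84a]{Roh84a} D. Rohrlich. On $L$-functions of elliptic curves and anticyclotomic towers. \emph{Invent. Math.} 75 (1984).

\bibitem[Roh84b]{Roh84b} D. Rohrlich. On $L$-functions of elliptic curves and cyclotomic towers. \emph{Invent. Math.} 75 (1984).

\bibitem[Sen88]{Sen88} S. Sen. The analytic variation of $p$-adic Hodge structure. \emph{Ann. of Math.} 127 (1988).

\bibitem[Ser19]{Ser19} V. Serban. A finiteness result for $p$-adic families of Bianchi modular forms. arXiv:1902.03217.

\bibitem[Ser66]{Ser66} J.-P. Serre. D\'ependance d'exponentielles $p$-adiques. \emph{S\'eminaire Delange--Pisot--Poitou} 7 (1965/66).

\bibitem[Shi77]{Shi77} G. Shimura. On the periods of modular forms. \emph{Math. Ann.} 229 (1977).

\bibitem[Stu21]{Stu21} E. Stubley. Classical forms of weight one in ordinary families. arXiv:2111.04834.

\bibitem[Tat94]{Tat94} J. Tate. The non-existence of certain Galois extensions of $\Q$ unramified outside $2$. \emph{Contemp. Math.} 174 (1994).

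\bibitem[Vat02]{Vat02} V. Vatsal. Uniform distribution of Heegner points. \emph{Invent. Math.} 148 (2002).

\bibitem[Vig26]{Vig26} S. Vigni. Analytic rank one propagation in Hida families. arXiv:2608.13145.

\end{thebibliography}

\end{document}
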